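# About log n observations per unit are enough to correct the measurement error in nonlinear regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Outcomes are often regressed on nonlinear functions of unit effects, such as teacher value-added, that are estimated from few observations per unit. With $n$ units, general-purpose corrections for the resulting bias need the number $N$ of observations per unit to grow like a power of $n$. We show that $N\ge C\log n$ is enough in analytic models. A closed-form jackknife then reproduces the infeasible estimator, without normality, a prior, or precision independence. It also removes the incidental parameter bias in nonlinear panel models at no first-order cost in variance. The order $\log n$ cannot be improved. For bounded scores we find the exact constant and the minimax exponent below it. For regression on a threshold indicator with an analytic latent distribution, the critical $N$ is an explicit multiple of $(\log n)^2/\log\log n$.

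## 1. Introduction

Teachers, hospitals, firms and neighborhoods differ in ways that a researcher can only estimate, often from a few dozen records per unit. These estimates then become regressors, are sorted into categories, or serve as nuisance parameters in a nonlinear model. Their sampling error biases the results, and the bias does not average out across units.

Chen, Gu and Kwon (2025) study this problem for regression on value-added $\mu_i$. They show that regressing on empirical Bayes estimates relies on conditions like precision independence. For linear regression they recommend the classical correction, which can be run on student-level data with a leave-one-out instrument. For regression on a nonlinear $f(\mu_i)$, their findings are discouraging. Empirical Bayes works under a correct outcome model and a correct prior. Without these, and with normal noise of fixed variance, a non-analytic $f$ admits no polynomial rate. The nonlinear case is thus left without a counterpart to the classical correction.

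This paper supplies one and determines how much data it needs. Suppose that $n$ units have $N$ records each. How fast must $N$ grow with $n$ before we can do as well as if the unit effects were observed? This is the incidental parameter problem of Neyman and Scott (1948). The correction of Hahn and Newey (2004) needs $N\gg n^{1/3}$, and corrections of higher fixed order need smaller powers of $n$. We show that the right order is $\log n$.

Our first and main result is a general upper bound. Split each unit's records into $k$ equal groups. For a set $S$ of groups, let $\hat F_S$ be the unit's contribution to the estimating equations, computed by naive plug-in from those groups alone. Replace the usual contribution by
$$
\frac1{k!}\sum_{\emptyset\ne S\subset\{1,\dots,k\}}(-1)^{k-|S|}\,|S|^k\,\hat F_S. \tag{1}
$$
The total absolute weight in (1) grows exponentially in $k$. Nevertheless, with $k$ proportional to $N$, the bias is exponentially small in $N$ and the variance is unchanged to first order. When $N\ge C\log n$, second-stage regressions therefore have the limit distribution of the infeasible regression. Common parameters in models such as fixed-effects probit have the efficient $\sqrt{nN}$ limit. Under serial dependence, $N\gg(\log n)^2$ suffices.

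Second, no method improves on the order $\log n$. For bounded scores and an analytic $f$ that is not entire, we compute the constant $c^*(f)$ at which root-$n$ estimation becomes possible. We also find the minimax exponent at $N=c\log n$ for every $c$.

Third, we treat the indicator $\mathbf 1(\mu_i>\mu_0)$, the leading nonlinear example of Chen, Gu and Kwon. If the latent distribution is analytic, the infeasible regression can be reproduced once $N$ exceeds an explicit multiple of $(\log n)^2/\log\log n$. Below that multiple, root-$n$ estimation is impossible.

Formula (1) is the generalized jackknife of Quenouille (1956) and Schucany, Gray and Owen (1971), carried to the highest order that $k$ groups allow. For $k=2$ it is the half-panel jackknife of Dhaene and Jochmans (2015). Jiao and Han (2020) and Koltchinskii (2022) analyze jackknives of fixed order for smooth functionals. In panel models, Bonhomme, Jochmans and Weidner (2024) orthogonalize the likelihood to any fixed order, and Huang (2026) uses orthogonal moments when fixed effects are regressors. Jochmans and Weidner (2024) correct the distribution of noisy effects when $N\gg n^{1/4}$, under finite smoothness.

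More is known when the likelihood is specified. Some models have exact moment conditions for fixed $N$ (Bonhomme, 2012). Exponentially small bounds appear for discrete outcomes in Chernozhukov et al. (2013) and Davezies, D'Haultfœuille and Laage (2021). Dhaene and Weidner (2023) iterate a likelihood-based correction. We also recall, but have not consulted, subsequent work by Beyhum, Dhaene, Pakel and Weidner that obtains exponentially small bias for average effects along these lines. Our result needs no likelihood, covers common parameters, preserves efficiency, and comes with a matching lower bound.

Our exact thresholds use polynomial methods in the tradition of Cai and Low (2011). For binomial mixtures, such methods were developed by Tian, Kong and Valiant (2017), Vinayak et al. (2019), and Lee and Kennedy (2026). Those papers estimate the mixing distribution or its density and also find a change of regime near $N\asymp\log n$. The binomial singular values we use are classical (Diaconis, Khare and Saloff-Coste, 2008). We are not aware of earlier statements of the sharp root-$n$ thresholds.

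Section 2 gives the general result, and Section 3 gives the exact thresholds. The longer proofs are in the appendices.

## 2. Analytic functions of latent attributes

We observe $n$ independent units, which we call teachers. Teacher $i$ has records $W_{i1},\dots,W_{iN_i}$, drawn independently from a distribution $P_i$ with mean $x_i$ on a real separable Hilbert space $H$. In this section we condition on the $P_i$ and the $N_i$, so class size, noise distribution and teacher quality may be related in any way. Write $N=\min_iN_i$, and let $\mathbb E_n$ denote the average over teachers.

The *infeasible estimator* $\theta^*$ is the one we would compute if the $x_i$ were known. It solves
$$
\bar F(\theta):=\mathbb E_n[F(\theta,x_i)]=0
$$
for a given measurable $F:\Theta\times H\to\mathbb R^d$, where $\Theta\subset\mathbb R^d$ is a fixed compact set. Let $H_{\mathbb C}$ be the complexification of $H$.

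**Assumption 2.1.** There are positive constants $b,r,M,\kappa$, not depending on $n$ or $i$, such that:

1. $\mathbb E\exp(\|W_{ij}-x_i\|/b)\le2$.
2. $|F|\le M$. For each $i$ and $\theta_1\in\Theta$, there is a holomorphic map bounded by $M$ on $\{(\theta,x)\in\mathbb C^d\times H_{\mathbb C}:|\theta-\theta_1|<r,\ \|x-x_i\|<r\}$ that agrees with $F$ at the real points with $\theta\in\Theta$.
3. $\Theta$ contains the ball of radius $r$ around $\theta^*$, and $|\bar F(\theta)|\ge\kappa|\theta-\theta^*|$ on $\Theta$.

Analyticity is required only near the true $x_i$. Elsewhere, $F$ may be truncated in any way. Part (3) is an identification condition for the infeasible problem.

**Example 1.** Let $W_{ij}=(X_{ij},Y_{ij})$ be a student's test score and later outcome, with mean $x_i=(\mu_i,\nu_i)$. The regression of $\nu_i$ on $f(\mu_i)$ corresponds to $\theta=(\rho,\tau)$ and
$$
F(\theta,(\mu,\nu))=(1,f(\mu))'\,\{\nu-\rho-\tau f(\mu)\}.
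$$
Part (2) holds if the $x_i$ lie in a compact rectangle, $f$ is analytic on the corresponding interval, and $F$ is set to zero outside a small neighborhood of the rectangle. Part (3) holds for a large ball $\Theta$ if the sample variance of $f(\mu_i)$ stays away from zero. The regression need not be correctly specified, and $Y_{ij}$ may be correlated with the noise in $X_{ij}$.

Suppose $N_i=kq_i$, and split teacher $i$'s records into $k$ groups of size $q_i$. Let $\bar W_{i,S}$ be the mean of the records in the groups $S$, and let $\bar W_i$ be the mean of all of them. For a function $\Phi$ on $H$, define
$$
J_i\Phi=\frac1{k!}\sum_{\emptyset\ne S\subset\{1,\dots,k\}}(-1)^{k-|S|}|S|^k\,\Phi(\bar W_{i,S}),
\qquad \hat F_i(\theta)=J_iF(\theta,\cdot).
$$
Our estimator $\hat\theta$ is any measurable point of $\Theta$ that minimizes $|\mathbb E_n\hat F_i(\theta)|$ to within $1/(nN)$.

### 2.1. Why does the jackknife work?

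The following lemma concerns one teacher, so we drop the index $i$.

**Lemma 2.2.** Let Assumption 2.1(1) hold. Let $\Phi:H\to\mathbb C$ be measurable and bounded by $M$. Suppose it agrees near $x$ with a holomorphic function bounded by $M$ on the complex ball of radius $r$ around $x$, the agreement holding at all real points of that ball. There are $q_0$ and $C$, depending only on $b/r$, such that for $k\ge2$ and $q\ge q_0$,
$$
J\Phi=\Phi(x)+D\Phi(x)[\bar W-x]+Q+R.
$$
Here $\mathbb EQ=0$ and $\mathbb E|Q|^2\le CM^2/(kq)^2$. Moreover, $|R|\le MZ$ for a random variable $Z$ that does not depend on $\Phi$ and satisfies $\mathbb EZ^2\le9e^{-2k}$.

*Proof.* Let $y_s$ be the mean of group $s$ minus $x$. The $y_s$ are independent and centered, with $\mathbb E\|y_s\|^2\le2b^2/q$. Write the Taylor series as $\Phi(x+y)=\sum_lA_l(y,\dots,y)$, with $A_l$ symmetric and $l$-linear. The Cauchy and polarization inequalities (Mujica, 1986) give
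$$
|A_l(y,\dots,y)|\le M(\|y\|/r)^l,\qquad |A_l(y_1,\dots,y_l)|\le M(e/r)^l\prod_s\|y_s\|.
$$

*The polynomial part.* Fix $l<k$. Applying $J$ to the term of degree $l$ gives
$$
\sum_{s_1,\dots,s_l}A_l(y_{s_1},\dots,y_{s_l})\cdot\frac1{k!}\sum_{S\supset\{s_1,\dots,s_l\}}(-1)^{k-|S|}|S|^{k-l}.
$$
If the tuple has $a$ distinct entries, the inner sum is the $(k-a)$th finite difference of a monic polynomial of degree $k-l$. It is zero if $a<l$ and equals $(k-l)!$ if $a=l$. Thus $J$ turns this term into the $U$-statistic
$$
U_l=\binom kl^{-1}\sum_{s_1<\dots<s_l}A_l(y_{s_1},\dots,y_{s_l}).
$$
We have $U_0=\Phi(x)$ and $U_1=D\Phi(x)[\bar W-x]$. Put $Q=\sum_{2\le l<k}U_l$. Its summands are centered, and those with different index sets are orthogonal. Since $\binom kl^{-1}\le(l/k)^l\le l^2/k^2$ for $l\ge2$,
$$
\mathbb E|Q|^2\le\frac{M^2}{k^2}\sum_{l\ge2}l^2\Big(\frac{2e^2b^2}{r^2q}\Big)^l\le\frac{CM^2}{(kq)^2}
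$$
when $q_0$ is large.

*The remainder.* For every $y\in H$,
$$
\Big|\Phi(x+y)-\sum_{l<k}A_l(y,\dots,y)\Big|\le3M(2\|y\|/r)^k.
$$
For $\|y\|\le r/2$, this follows by summing the tail of the series. For $\|y\|>r/2$, bound $|\Phi|$ by $M$ and the $l$th term by $M2^{-l}(2\|y\|/r)^k$. Now take $y=|S|^{-1}\sum_{s\in S}y_s$. The factor $|S|^k$ in $J$ cancels, and so $|R|\le MZ$ with
$$
Z=\frac3{k!}\sum_S\Big(\frac2r\Big\|\sum_{s\in S}y_s\Big\|\Big)^k.
$$
By the Bernstein inequality in Hilbert space (Pinelis and Sakhanenko, 1986), a sum of $m$ centered records has norm above $u$ with probability at most $2\exp\{-u^2/(4mb^2+2bu)\}$. Its $L^p$ norm is therefore at most an absolute constant times $b(\sqrt{mp}+p)$. With $m\le kq$ and $p=2k$, the $L^{2k}$ norm of $\sum_{s\in S}y_s$ is at most $C_0bk/\sqrt q$, where $C_0$ is absolute. There are fewer than $2^k$ sets $S$, and $k!\ge(k/e)^k$. Hence
$$
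(\mathbb EZ^2)^{1/2}\le3\Big(\frac{4eC_0b}{r\sqrt q}\Big)^k\le3e^{-k}
$$
when $q_0$ is large. ∎

The large weights thus cancel exactly on the first $k$ Taylor terms. They act only on a remainder small enough to absorb them. Averaging over teachers gives the main theorem. Let
$$
\Gamma=\partial_\theta\bar F(\theta^*),\qquad \xi_i=D_xF(\theta^*,x_i)[\bar W_i-x_i].
$$

**Theorem 2.3.** Let Assumption 2.1 hold. If $k\ge\log(nN)$ and every $q_i\ge q_0$, then as $n\to\infty$:

1. $\displaystyle\hat\theta-\theta^*=-\Gamma^{-1}\mathbb E_n[\xi_i]+O_P\Big(\frac1{\sqrt n\,N}\Big)$, and $\mathbb E_n[\xi_i]=O_P\big((nN)^{-1/2}\big)$.
2. $\mathbb E_n\big|\hat F_i(\hat\theta)-F(\theta^*,x_i)-\xi_i\big|^2=o_P(1/N)$.

The conditions on $k$ and $q_i$ can be met for all large $n$ whenever $N\ge2q_0\log n$, after discarding fewer than $k$ records per teacher. The terms $\xi_i$ are exactly centered, so the expansion contains no bias term. In Example 1, $\sqrt n(\hat\theta-\theta^*)\to0$ in probability. If teachers are sampled from a population, $\hat\theta$ then has the same limit distribution as least squares on the true $(\nu_i,f(\mu_i))$.

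### 2.2. Nonlinear models with fixed effects

Often the attribute is not a mean. Let $Z_{ij}$ be the raw records, and let $\mathbb E_i$ denote expectation for teacher $i$. Suppose the fixed effect $\alpha_i(\theta)$ and the parameter $\theta^*$ are defined by
$$
\mathbb E_i\,g(Z_{ij},\theta,\alpha_i(\theta))=0,\qquad
\mathbb E_n\big[\mathbb E_i\,h(Z_{ij},\theta^*,\alpha_i(\theta^*))\big]=0.
$$
Here $\alpha$ ranges over a compact $\mathcal A\subset\mathbb R^{d'}$, and $g$ and $h$ have dimensions $d'$ and $d$. By stacking equations in $h$, this covers common parameters, average effects, and second-stage regressions on $\alpha_i$.

**Assumption 2.4.** There are positive constants $b,\kappa$ and a bounded complex neighborhood $\Omega$ of $\Theta\times\mathcal A$, symmetric under conjugation, such that:

1. $g(z,\cdot)$ and $h(z,\cdot)$ are holomorphic on $\Omega$ and real at real points, and $\mathbb E_i\exp\{\sup_\Omega(|g|+|h|)/b\}\le2$.
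2. For all $i$ and $\theta\in\Theta$, the ball of radius $\kappa$ around $\alpha_i(\theta)$ lies in $\mathcal A$, and $|\mathbb E_i\,g(Z_{ij},\theta,\alpha)|\ge\kappa|\alpha-\alpha_i(\theta)|$ on $\mathcal A$.

To compute $\hat F_S$ in (1), estimate $\alpha$ by minimizing the norm of the sample mean of $g$ over the groups in $S$. Then average $h$ over the same records, and clip each coordinate at $\pm2b$.

**Proposition 2.5.** Under Assumption 2.4, this construction satisfies Assumption 2.1(1)–(2), with other constants. The term $\xi_i$ is the centered sample mean of
$$
h-\mathbb E_i[\partial_\alpha h]\,\mathbb E_i[\partial_\alpha g]^{-1}g,
$$
evaluated at $(\theta^*,\alpha_i(\theta^*))$.

Consider a balanced panel with a correctly specified likelihood, and let $g$ and $h$ be the scores for $\alpha$ and $\theta$. Then $\theta^*$ is the true value $\theta_0$, the display is the efficient score, and $-\Gamma$ is the average efficient information. Suppose that Assumption 2.1(3) holds and $-\Gamma\to\mathcal I$. Theorem 2.3 and Lyapunov's theorem give
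$$
\sqrt{nN}\,(\hat\theta-\theta_0)\Rightarrow\mathcal N(0,\mathcal I^{-1})\qquad\text{whenever } N\ge C\log n.
$$
This is the limit that Hahn and Newey (2004) obtain for $N\gg n^{1/3}$. Fixed-effects probit with bounded regressors and bounded effects satisfies Assumption 2.4 for a large interval $\mathcal A$, because its log likelihood is analytic and strictly concave in $\alpha$.

### 2.3. Implementation

In a balanced panel, take $q=\lfloor N/\lceil\log(nN)\rceil\rfloor$ and $k=\lfloor N/q\rfloor$. This leaves fewer than $\sqrt N$ records unused, which does not affect the limit. The number $2^k-1$ of subsamples is polynomial in $nN$.

Standard errors come from the usual sandwich formula with middle matrix $\mathbb E_n[\hat F_i(\hat\theta)\hat F_i(\hat\theta)']$. Theorem 2.3(2) justifies it in both leading cases. For a second-stage regression, $\hat F_i(\hat\theta)$ approximates the infeasible score $F(\theta^*,x_i)$. For a correctly specified likelihood, that score vanishes and $\hat F_i(\hat\theta)$ approximates $\xi_i$ on the scale $N^{-1/2}$. By (A.1) below, difference quotients of $\mathbb E_n\hat F_i$ with step $(nN)^{-1/4}$ estimate $\Gamma$ consistently.

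Dynamic models cost one more logarithm.

**Corollary 2.6.** Suppose each unit's $N$ records are strictly stationary, with $\beta$-mixing coefficients at most $Ce^{-c\ell}$ at lag $\ell$, uniformly in $i$. Let Assumption 2.1 hold for their marginal distributions, and let $N/(\log n)^2\to\infty$. Then an estimator that uses a fraction $1-o(1)$ of the records satisfies
$$
\hat\theta-\theta^*=-\Gamma^{-1}\mathbb E_n[\xi_i]+o_P\big((nN)^{-1/2}\big),
$$
with $\xi_i$ computed from the records used.

*Proof.* Form blocks of length $L$, separated by gaps of length $\ell=\lceil(2/c)\log(nN)\rceil$, where $\ell\ll L\ll\sqrt N$. By Berbee's (1979) coupling, the joint law of all blocks is within total variation $CnNe^{-c\ell}=o(1)$ of the law with independent blocks. Block means satisfy Assumption 2.1(1) by Jensen's inequality. Apply Theorem 2.3 with block means as records. There are $N'\sim N/L\gg\sqrt N\gg\log(nN)$ of them per unit, so the remainder is $O_P(n^{-1/2}/N')=o_P((nN)^{-1/2})$. ∎

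## 3. Exact class sizes for regression on $f(\mu_i)$

We now return to Example 1 and ask what any estimator can achieve. Let the $P_i$ be independent draws from a population of distributions on $[0,1]^2$, each yielding $N$ records $(X_{ij},Y_{ij})$. For a bounded nonconstant $f$, the target and its infeasible estimator are
$$
\tau_0=\frac{\operatorname{cov}(\nu_i,f(\mu_i))}{\operatorname{var}f(\mu_i)},\qquad
\tau^*=\frac{\operatorname{cov}_n(\nu_i,f(\mu_i))}{\operatorname{var}_nf(\mu_i)}.
$$
Let $\mathcal Q$ contain all populations with $\operatorname{var}f(\mu_i)\ge v_0$, where $v_0$ is half the variance of $f$ under the uniform distribution on $[0,1]$. Let $R(n,N)$ be the minimax root mean squared error for $\tau_0$ over $\mathcal Q$.

Analyticity is measured by the ellipses
$$
E_t=\{z\in\mathbb C:|z|+|1-z|<\cosh t\}.
$$
Let $t(f)$ be the supremum of those $t$ for which $f$ extends holomorphically to $E_t$. The cost of noise is measured by
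$$
\psi(\lambda)=\tfrac12(1+\lambda)\log(1+\lambda)+\tfrac12(1-\lambda)\log(1-\lambda),\qquad 0\le\lambda\le1.
$$
For $c>0$, let $\lambda_c$ be the largest $\lambda\in(0,1]$ with $\psi(\lambda)\le1/(2c)$. Since $\psi$ is strictly convex and $\psi(\lambda)\sim\lambda^2/2$ at zero, $c\lambda_c$ increases continuously from $0$ to $\infty$. Define $c^*$ by
$$
c^*\lambda_{c^*}\,t(f)=\tfrac12.
$$

**Theorem 3.1.** Let $f$ be analytic on $[0,1]$ and not entire, so that $0<t(f)<\infty$.

1. If $\liminf N/\log n>c^*$, then $R(n,N)=O(n^{-1/2})$, and some estimator satisfies $\sqrt n(\hat\tau-\tau^*)\to0$ in probability, uniformly over $\mathcal Q$.
2. For every $c>0$,
$$
\limsup_{n\to\infty}\frac{\log R(n,\lfloor c\log n\rfloor)}{\log n}=-\min\big\{\tfrac12,\ c\lambda_c\,t(f)\big\}.
$$

In particular, $\sqrt n\,R(n,N)$ is unbounded if $\limsup N/\log n<c^*$.

The last statement follows from (2) because $R(n,N)$ is nonincreasing in $N$. It shows that the order $\log n$ in Theorem 2.3 cannot be lowered.

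Two obstacles produce the exponent. A class of size $N$ identifies polynomials in $\mu_i$ only up to degree $N$. In addition, estimating the orthogonal polynomial of degree $\lambda N$ inflates the standard error by about $e^{N\psi(\lambda)}$. If $t(f)\ge\log2$, only the first obstacle matters, and $c^*=1/(2t(f))$. As $t(f)\to0$, the second dominates, and $c^*\sim1/(4t(f)^2)$. The constant can be small. For the steep logistic curve $f(\mu)=1/(1+e^{-10(\mu-1/2)})$, we have $\sinh t(f)=\pi/5$ and $c^*\approx0.9$.

When $f$ is an indicator, the smoothness must come from the population. Fix $t>0$ and $B\ge1$. Let $\mathcal Q(t,B)$ contain those populations in $\mathcal Q$ for which $\mu_i$ has a density $\gamma_0$, and both $\gamma_0$ and
$$
\gamma_1(\mu)=\gamma_0(\mu)\,\mathbb E[\nu_i\mid\mu_i=\mu]
$$
extend to holomorphic functions on $E_t$ bounded by $B$. The dependence of the noise on $\mu_i$ remains unrestricted.

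**Theorem 3.2.** Let $f(\mu)=\mathbf 1(\mu>\mu_0)$ with $0<\mu_0<1$, and put
$$
N^*=\frac{(\log n)^2}{4t^2\log\log n}.
$$

1. If $\liminf N/N^*>1$, some estimator satisfies $\sqrt n(\hat\tau-\tau^*)\to0$ in probability, uniformly over $\mathcal Q(t,B)$.
2. If $\limsup N/N^*<1$, then $\sqrt n$ times the minimax root mean squared error over $\mathcal Q(t,B)$ tends to infinity.

In both theorems, the estimator replaces $f$ by a partial sum of its Legendre series and estimates that polynomial without bias. It extends the leave-one-out correction from linear functions to polynomials of degree about $\log n$.

## 4. Conclusion

The classical measurement error correction extends to nonlinear models once each unit has on the order of $\log n$ records. The extension uses no prior and no model for the noise. That order is necessary in general, and for bounded scores the threshold can be located exactly.

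The results have limits. They are asymptotic, we report no simulations, and the constant $q_0$ is not optimized. Theorem 2.3 requires uniform regularity across units and does not cover time effects. The lower bounds concern projection coefficients, for which no outcome model is imposed. A correctly specified likelihood can need fewer records, as conditional logit shows. We do not determine the smallest sufficient $N$ for a particular likelihood such as probit.

## References

Berbee, H. (1979). *Random Walks with Stationary Increments and Renewal Theory*. Mathematisch Centrum.

Bonhomme, S. (2012). Functional differencing. *Econometrica*, 80, 1337–1385.

Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem. arXiv:2412.10304.

Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Annals of Statistics*, 39, 1012–1041.

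Chen, J., Gu, J. and Kwon, S. (2025). Empirical Bayes shrinkage (mostly) does not correct the measurement error in regression. arXiv:2503.19095.

Chernozhukov, V., Fernández-Val, I., Hahn, J. and Newey, W. (2013). Average and quantile effects in nonseparable panel models. *Econometrica*, 81, 535–580.

Davezies, L., D'Haultfœuille, X. and Laage, L. (2021). Identification and estimation of average marginal effects in fixed effects logit models. arXiv:2105.00879.

Dhaene, G. and Jochmans, K. (2015). Split-panel jackknife estimation of fixed-effect models. *Review of Economic Studies*, 82, 991–1030.

Dhaene, G. and Weidner, M. (2023). Approximate functional differencing. *SERIEs*, 14, 379–416.

Diaconis, P., Khare, K. and Saloff-Coste, L. (2008). Gibbs sampling, exponential families and orthogonal polynomials. *Statistical Science*, 23, 151–178.

Hahn, J. and Newey, W. (2004). Jackknife and analytical bias reduction for nonlinear panel models. *Econometrica*, 72, 1295–1319.

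Huang, J. (2026). Fixed effects as generated regressors. arXiv:2602.08899.

Jiao, J. and Han, Y. (2020). Bias correction with jackknife, bootstrap, and Taylor series. *IEEE Transactions on Information Theory*, 66, 4392–4418.

Jochmans, K. and Weidner, M. (2024). Inference on a distribution from noisy draws. *Econometric Theory*, 40, 60–97.

Koltchinskii, V. (2022). Estimation of smooth functionals of covariance operators: jackknife bias reduction and bounds in terms of effective rank. arXiv:2205.10280.

Lee, J. and Kennedy, E. H. (2026). Minimax rates for learning smooth populations of parameters. arXiv:2610.04135.

Mujica, J. (1986). *Complex Analysis in Banach Spaces*. North-Holland.

Neyman, J. and Scott, E. L. (1948). Consistent estimates based on partially consistent observations. *Econometrica*, 16, 1–32.

Pinelis, I. F. and Sakhanenko, A. I. (1986). Remarks on inequalities for large deviation probabilities. *Theory of Probability and Its Applications*, 30, 143–148.

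Quenouille, M. H. (1956). Notes on bias in estimation. *Biometrika*, 43, 353–360.

Schucany, W. R., Gray, H. L. and Owen, D. B. (1971). On bias reduction in estimation. *Journal of the American Statistical Association*, 66, 524–533.

Szegő, G. (1975). *Orthogonal Polynomials*, 4th ed. American Mathematical Society.

Tian, K., Kong, W. and Valiant, G. (2017). Learning populations of parameters. *Advances in Neural Information Processing Systems*, 30.

Vinayak, R. K., Kong, W., Valiant, G. and Kakade, S. (2019). Maximum likelihood estimation for learning populations of parameters. *International Conference on Machine Learning*, 36.

## Appendix A. Proof of Theorem 2.3

Put $\epsilon=(nN)^{-1/2}$ and $\delta=n^{-1/2}N^{-1}$, so that $\epsilon^2\le\delta\le\epsilon$. Fix $\theta_1\in\Theta$. For complex $\theta$ with $|\theta-\theta_1|<r$, apply Lemma 2.2 to each coordinate of the holomorphic extension of $F(\theta,\cdot)$, set to zero outside its domain. This gives a linear term $\xi_i(\theta)$ and a term $Q_i(\theta)$.

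Both terms are built from Taylor coefficients in $x$, so they are holomorphic in $\theta$. They are centered and independent across teachers, with
$$
\mathbb E|\xi_i(\theta)|^2\le C/N,\qquad \mathbb E|Q_i(\theta)|^2\le C/N^2.
$$
For real $\theta\in\Theta$ in this ball, the lemma applied to $F(\theta,\cdot)$ itself gives
$$
\hat F_i(\theta)=F(\theta,x_i)+\xi_i(\theta)+Q_i(\theta)+R_i(\theta),\qquad |R_i(\theta)|\le CZ_i.
$$
Here $Z_i$ does not depend on $\theta$, and $\mathbb EZ_i^2\le9e^{-2k}\le9\epsilon^4$.

If $G$ is holomorphic on a ball of radius $r$ in $\mathbb C^d$, then on the concentric ball of radius $r/2$,
$$
\sup\big(|G|^2+|\partial G|^2\big)\le C\int|G|^2,
$$
where the integral is over the larger ball. Apply this to $\mathbb E_n\xi_i(\cdot)$ and $\mathbb E_nQ_i(\cdot)$, and take expectations. On the smaller ball, the first function and its derivative are uniformly $O_P(\epsilon)$, and the second is uniformly $O_P(\delta)$. Finitely many such balls cover $\Theta$, so
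$$
\sup_{\theta\in\Theta}|\mathbb E_n\hat F_i(\theta)-\bar F(\theta)|=O_P(\epsilon). \tag{A.1}
$$
The second derivatives of $\bar F$ are bounded near $\theta^*$ by Cauchy's inequality. Hence, uniformly over $|\theta-\theta^*|\le r/2$,
$$
\mathbb E_n\hat F_i(\theta)=\Gamma(\theta-\theta^*)+\mathbb E_n\xi_i+O_P\big(|\theta-\theta^*|^2+\epsilon|\theta-\theta^*|+\delta\big). \tag{A.2}
$$

Assumption 2.1(3) implies $\|\Gamma^{-1}\|\le1/\kappa$. Thus $\tilde\theta=\theta^*-\Gamma^{-1}\mathbb E_n\xi_i$ is within $O_P(\epsilon)$ of $\theta^*$, and it lies in $\Theta$ with probability tending to one. By (A.2), $\mathbb E_n\hat F_i(\tilde\theta)=O_P(\delta)$. The definition of $\hat\theta$ then gives $\mathbb E_n\hat F_i(\hat\theta)=O_P(\delta)$. By (A.1),
$$
\kappa|\hat\theta-\theta^*|\le|\bar F(\hat\theta)|=O_P(\epsilon).
$$
Evaluating (A.2) at $\hat\theta$ yields $\Gamma(\hat\theta-\tilde\theta)=O_P(\delta)$, which proves (1).

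For (2), apply the same bound on holomorphic functions to each teacher. Near $\theta^*$, the function $F(\cdot,x_i)+\xi_i(\cdot)+Q_i(\cdot)$ has a Lipschitz constant whose second moment is bounded uniformly in $i$. The average in (2) is therefore
$$
O_P\big(|\hat\theta-\theta^*|^2+N^{-2}+\epsilon^4\big)=o_P(1/N).\qquad∎
$$

## Appendix B. Proof of Proposition 2.5

Let $H_{\mathbb C}$ be the space of square-integrable holomorphic maps $x=(x_g,x_h):\Omega\to\mathbb C^{d'+d}$. Let $H$ be the real subspace of maps that commute with conjugation, and put $W_{ij}=(g(Z_{ij},\cdot),h(Z_{ij},\cdot))$. Assumption 2.4(1) gives Assumption 2.1(1) with a larger constant. It also gives $|x_i|\le b$ on $\Omega$. On a smaller complex neighborhood of $\Theta\times\mathcal A$, the norm of $x$ bounds $x$ and its first two derivatives uniformly.

Let $\hat\alpha(\theta,x)$ be a measurable minimizer of $|x_g(\theta,\cdot)|$ over $\mathcal A$. Let $F(\theta,x)$ be $x_h(\theta,\hat\alpha(\theta,x))$ with its coordinates clipped at $\pm2b$. Then $F$ is bounded, and $F(\theta,\bar W_{i,S})$ is the quantity described in the text.

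Fix $i$ and $\theta_1\in\Theta$. Put $\alpha_1=\alpha_i(\theta_1)$ and $A=\partial_\alpha x_{i,g}(\theta_1,\alpha_1)$. Assumption 2.4(2) gives $\|A^{-1}\|\le1/\kappa$. For complex $(\theta,x)$ with $|\theta-\theta_1|<r$ and $\|x-x_i\|<r$, consider the map
$$
\alpha\mapsto\alpha-A^{-1}x_g(\theta,\alpha)
$$
on the complex ball $|\alpha-\alpha_1|\le r_1$. Its derivative has norm at most $C(r_1+r)$, and it moves the center by at most $Cr$. Choose $r_1<\kappa$ small, and then $r$ small, independently of $i$ and $\theta_1$. The map is then a contraction of the ball. Its fixed point is a uniform limit of holomorphic iterates, so it is holomorphic in $(\theta,x)$. It is real when $(\theta,x)$ is real.

For real $(\theta,x)$, this fixed point is a zero of $x_g(\theta,\cdot)$ in $\mathcal A$. Any zero $\alpha\in\mathcal A$ satisfies
$$
\kappa|\alpha-\alpha_1|\le|x_{i,g}(\theta_1,\alpha)|\le Cr.
$$
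For small $r$, it therefore lies in the ball and equals the fixed point. So $\hat\alpha$ is the fixed point. The clipping is inactive for small $r$, which proves Assumption 2.1(2). Implicit differentiation in $x$ gives the formula for $\xi_i$. ∎

## Appendix C. Proofs of Theorems 3.1 and 3.2

Let $L_l$ be the orthonormal Legendre polynomials on $[0,1]$, and put $f_l=\int_0^1fL_l$. We use the following standard facts (Szegő, 1975).

- $|L_l|\le\sqrt{2l+1}$ on $[0,1]$, and $|L_l|\le\sqrt{2l+1}\,e^{tl}$ on $E_t$.
- A function that is holomorphic on $E_t$ and bounded by $B$ has coefficients at most $C_{t,t'}Be^{-t'l}$ in absolute value, for each $t'<t$. For analytic $f$, $\limsup|f_l|^{1/l}=e^{-t(f)}$.
- For $p\le l$, $\int_0^1\{\mu(1-\mu)\}^pL_l^{(p)}L_{l'}^{(p)}\,d\mu=\mathbf 1(l=l')\,(l+p)!/(l-p)!$.

For $l\le N$, define
$$
V_{N,l}=\prod_{a=1}^l\frac{N+1+a}{N+1-a}.
$$
Since $\psi'=\operatorname{artanh}$ is increasing, comparing a sum with an integral gives
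$$
2(N+1)\,\psi\Big(\frac l{N+1}\Big)\le\log V_{N,l}\le2(N+1)\,\psi\Big(\frac{l+1}{N+1}\Big). \tag{C.1}
$$

For a polynomial $w=\sum_{l\le N}w_lL_l$, form $U[w]$ by replacing each power $\mu^p$ with the average of all products of $p$ distinct variables among $X_1,\dots,X_N$.

**Lemma C.1.** Let the $X_j$ be i.i.d. in $[0,1]$ with mean $\mu$. Then $\mathbb EU[w]=w(\mu)$, and
$$
\operatorname{var}U[w]\le S_{N,w}(\mu):=\sum_{p=1}^N\frac{w^{(p)}(\mu)^2\{\mu(1-\mu)\}^p}{p!^2\binom Np},
$$
with equality for Bernoulli variables. Moreover,
$$
\int_0^1S_{N,w}=\sum_lw_l^2(V_{N,l}-1),\qquad
\sup_{[0,1]}\sqrt{S_{N,w}}\le\sum_l|w_l|(2l+1)\sqrt{V_{N,l}-1}.
$$

*Proof.* Expanding around $\mu$ gives $U[w]=\sum_pw^{(p)}(\mu)\,e_p/p!$, where $e_p$ is the average of the products of $p$ distinct variables $X_j-\mu$. The $e_p$ are orthogonal, with second moments $(\operatorname{var}X_j)^p/\binom Np$. Also $\operatorname{var}X_j\le\mu(1-\mu)$, with equality in the Bernoulli case. This proves the variance bound.

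The integral follows from the orthogonality of the derivatives and the Chu–Vandermonde identity,
$$
\sum_{p=0}^l\frac{(l+p)!}{(l-p)!\,p!^2\binom Np}={}_2F_1(-l,l+1;-N;1)=V_{N,l}.
$$

A polynomial $P$ of degree at most $D$ satisfies $\sup|P|\le(D+1)\|P\|_2$ on $[0,1]$, and hence $\sup|P|\le(D+1)^2\|P\|_1$. Apply this to the nonnegative polynomial $S_{N,L_l}$, which has degree at most $2l$. The last claim follows because $\sqrt{S_{N,w}(\mu)}$ is a seminorm in $w$. ∎

The next lemma gives the lower bounds. Its use of a coin flip as the outcome follows Chen, Gu and Kwon (2025).

**Lemma C.2.** Let $u=\sum_{l\ge1}u_lL_l$ be a polynomial with $|u|\le1$ on $[0,1]$ and $\sum_{l\le N}u_l^2/V_{N,l}\le1/n$. There are two populations in $\mathcal Q$, with $\gamma_0=1$ and with $\gamma_1=\frac12$ and $\gamma_1=\frac12(1+u)$ respectively, such that every estimator has root mean squared error at least $c_f|\sum_lf_lu_l|$ under one of them. The constant $c_f>0$ depends only on $f$.

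*Proof.* Let $\nu_i\in\{0,1\}$ be a fair coin, and set $Y_{ij}=\nu_i$. Given $\nu_i$, draw $\mu_i$ from the density $1+(2\nu_i-1)u$, and let the $X_{ij}$ be Bernoulli$(\mu_i)$. Then $\mu_i$ is uniform and $\tau_0=\sum_lf_lu_l/(4v_0)$. We compare this population with the one that has $u=0$.

The pair $(\nu_i,K)$, with $K=\sum_jX_{ij}$, is sufficient for one teacher. Work under $u=0$. By Lemma C.1, $\mathbb EU[w]^2=\sum_lw_l^2V_{N,l}$ for all $w$. So $U[L_0],\dots,U[L_N]$ form an orthogonal basis for the functions of $K$, with squared norms $V_{N,l}$. Also $\mathbb E[u(\mu_i)U[L_l]]=u_l$. The likelihood ratio is $1+(2\nu_i-1)\mathbb E[u(\mu_i)\mid K]$, so the $\chi^2$ divergence is
$$
\mathbb E\big(\mathbb E[u(\mu_i)\mid K]\big)^2=\sum_{l\le N}u_l^2/V_{N,l}\le1/n.
$$
For $n$ teachers, the total variation distance is at most $\frac12\sqrt{e-1}<1$. Le Cam's two-point bound completes the proof. ∎

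**The estimator.** Fix $m\le N-1$. Let $w$ be the Legendre partial sum of degree $m$ of either $f$ or $f^2$. Let $U_{i,-j}[w]$ be computed from teacher $i$'s scores other than $X_{ij}$. Given $P_i$, the statistics
$$
\frac1N\sum_jU_{i,-j}[w]\qquad\text{and}\qquad\frac1N\sum_jY_{ij}U_{i,-j}[w]
$$
have means $w(\mu_i)$ and $\nu_iw(\mu_i)$. By Minkowski's inequality, their conditional standard deviations are at most
$$
\sqrt{S_{N-1,w}(\mu_i)}+|w(\mu_i)|/\sqrt N. \tag{C.2}
$$

Averaging these statistics and $\bar Y_i$ over teachers estimates $\mathbb E_nf(\mu_i)$, $\mathbb E_nf(\mu_i)^2$, $\mathbb E_n\nu_if(\mu_i)$ and $\mathbb E_n\nu_i$. Let $\Delta$ be the vector of the four errors. Define $\hat\tau$ by inserting the estimates into the formula for $\tau^*$, flooring the denominator at $v_0/2$, and clipping the result at $\pm v_0^{-1/2}$.

This map is bounded, and it is uniformly Lipschitz near the population moments. So the root mean squared error of $\hat\tau$ is at most $C(n^{-1/2}+\|\Delta\|_{L^2})$. If $\sqrt n\|\Delta\|_{L^2}\to0$ uniformly, then $\sqrt n(\hat\tau-\tau^*)\to0$ in probability, uniformly.

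**Proof of Theorem 3.1.** Write $t=t(f)$ and fix $t'<t$. Both $f$ and $f^2$ are holomorphic on $E_t$. Their coefficients are therefore $O(e^{-t'l})$, and their partial sums have uniform error $O(e^{-t'm})$. If $m+1\le\lambda N$ with $\lambda\le1$, then (C.1) and the convexity of $\psi$ give
$$
\sqrt{V_{N-1,l}}\le e^{(l+1)\psi(\lambda)/\lambda}\qquad(l\le m). \tag{C.3}
$$
By (C.2) and Lemma C.1, uniformly over $\mathcal Q$,
$$
\|\Delta\|_{L^2}\le Ce^{-t'm}+\frac C{\sqrt n}\Big\{N^{-1/2}+\sum_{l\le m}(2l+1)e^{-t'l}\sqrt{V_{N-1,l}-1}\Big\}. \tag{C.4}
$$

*Part (1).* Choose $c$ with $c^*<c<\liminf N/\log n$. Since $c\lambda_ct>1/2$, we can choose $\lambda\le\lambda_c$ and $t'<t$ with $c\lambda t'>1/2$. Then $\psi(\lambda)\le1/(2c)<t'\lambda$. Take $m+1=\lfloor\lambda c\log n\rfloor$.

The first term in (C.4) is $o(n^{-1/2})$. By (C.3), the sum in (C.4) is dominated by a convergent series. Each of its terms tends to zero, because $V_{N-1,l}\to1$ for fixed $l$. Hence $\sqrt n\|\Delta\|_{L^2}\to0$.

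*Part (2), upper bound.* Let $N=\lfloor c\log n\rfloor$ and $m+1=\lfloor\lambda_cN\rfloor$. By (C.3), the sum in (C.4) is at most
$$
CN^2\max\{1,e^{N\psi(\lambda_c)-t'\lambda_cN}\}.
$$
Since $e^{N\psi(\lambda_c)}\le\sqrt n$, we get $R(n,N)\le CN^2(n^{-1/2}+e^{-t'\lambda_cN})$. Now let $t'\uparrow t$.

*Part (2), lower bound.* Fix $l\ge1$ with $f_l\ne0$. Lemma C.2 with $u=n^{-1/2}L_l$ shows that $R(n,N)\ge c_f|f_l|n^{-1/2}$ for large $n$.

Next, let $m\to\infty$ along a sequence with $|f_m|=e^{-(t+o(1))m}$. Put $N=\lceil m/\lambda_c\rceil-1$ and $n=\lceil e^{N/c}\rceil$, so that $N=\lfloor c\log n\rfloor$ for large $m$. If $\lambda_c=1$, then $m>N$, and $u=(2m+1)^{-1/2}L_m$ satisfies the conditions of Lemma C.2. If $\lambda_c<1$, then $\psi(\lambda_c)=1/(2c)$, and (C.1) gives $V_{N,m}\ge n^{1-o(1)}$. In that case take
$$
u=\min\big\{(2m+1)^{-1/2},\,(V_{N,m}/n)^{1/2}\big\}L_m.
$$
In both cases, $R(n,N)\ge n^{-o(1)}|f_m|=n^{-c\lambda_ct-o(1)}$ along this sequence. ∎

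**Proof of Theorem 3.2.** Write $2\mu_0-1=\cos\vartheta$, and let $\mathsf P_l$ be the usual Legendre polynomials on $[-1,1]$. Their integration formula and Laplace's asymptotic formula (Szegő, 1975, Theorem 8.21.2) give
$$
f_l=\frac{\mathsf P_{l-1}(\cos\vartheta)-\mathsf P_{l+1}(\cos\vartheta)}{2\sqrt{2l+1}}
=\sqrt{\frac{\sin\vartheta}\pi}\,\frac{\sin\{(l+\frac12)\vartheta-\frac\pi4\}}l+O(l^{-2}).
$$
Thus $|f_l|\le C/l$, and $f_l^2+f_{l+1}^2\ge1/(Cl^2)$ for large $l$.

*Part (1).* Take $m=\lceil(1+\eta)\log n/(2t)\rceil$. For small $\eta>0$, there is $\zeta>0$ such that $(m+1)^2/N\le(1-2\zeta)\log(m+1)$ for large $n$. In particular, $m/N\to0$. The function $x^2/\log x$ increases on $[2,\infty)$, so (C.1) gives, for $1\le l\le m$ and large $n$,
$$
\log V_{N-1,l}\le(1+o(1))\frac{(l+1)^2}N\le(1-\zeta)\log(l+1).
$$
Let $w$ be the partial sum of $f=f^2$. By dominated convergence,
$$
\int_0^1S_{N-1,w}=\sum_{l\le m}f_l^2(V_{N-1,l}-1)\to0.
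$$

Each coordinate of $\Delta$ is an average of $n$ i.i.d. terms. Its mean is either zero or $\int(w-f)\gamma_a$ with $a\in\{0,1\}$. The coefficients of $\gamma_a$ are $O(e^{-t'l})$, so this mean is $O(e^{-t'm})$, which is $o(n^{-1/2})$ for $t'$ close to $t$. Since $\gamma_0\le B$, (C.2) bounds the variance of each coordinate by
$$
\frac Cn\Big\{\int(w-f)^2+\int S_{N-1,w}+\frac1N\Big\}=o(1/n).
$$
Hence $\sqrt n\|\Delta\|_{L^2}\to0$ uniformly over $\mathcal Q(t,B)$.

*Part (2).* Take $m=\lfloor(1-\eta)\log n/(2t)\rfloor$ and $\mathcal L=\{l:(1-\eta)m\le l\le m\}$. We have $\psi(\lambda)\ge\lambda^2/2$. So for small $\eta>0$, (C.1) yields $\zeta>0$ such that, for large $n$,
$$
V_{N,l}\ge e^{l^2/(N+1)}\ge m^{1+\zeta}\qquad(l\in\mathcal L,\ l\le N).
$$
Put $\omega^2=\sum_{l\in\mathcal L}f_l^2$, which is at least $1/(Cm)$, and define
$$
u=\Big(\frac{m^{1+\zeta}}n\Big)^{1/2}\frac1\omega\sum_{l\in\mathcal L}f_lL_l.
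$$
Then $\sum_{l\le N}u_l^2/V_{N,l}\le1/n$. By the Cauchy–Schwarz inequality,
$$
\sup_{E_t}|u|\le(m^{1+\zeta}/n)^{1/2}(m+1)e^{tm}\to0.
$$
Both populations of Lemma C.2 therefore belong to $\mathcal Q(t,B)$ for large $n$. The minimax root mean squared error is at least
$$
c_f\,\omega\,(m^{1+\zeta}/n)^{1/2}\ge m^{\zeta/2}/(C\sqrt n),
$$
and $m\to\infty$. ∎
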